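\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{main}{Main Theorem}
\newcommand{\proof}{\noindent{\it Proof: }}
\newcommand{\qed}{\hspace*{\fill}$\Box$\vspace{5mm}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Fl}{{\cal F}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\so}{{\mathfrak{so}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\begin{center}
\Large\sc Good reduction of regular elliptic surfaces\\[1cm]
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

Regular elliptic surfaces have big monodromy, and we show that this restricts their reduction modulo primes.
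For large geometric genus and any finite set $S$ of primes, the elliptic surfaces with a section over $\Q$ which have good reduction outside $S$ are not Zariski dense in moduli. Only finitely many of them, up to isomorphism over $\Qb$, are Hodge generic.
Both facts follow from a non-density theorem for general families of surfaces with big monodromy. It extends the method of Lawrence and Venkatesh to weight two, without assuming that Galois representations are semisimple.

\section*{Introduction}

Faltings \cite{Fa} proved the conjecture of Shafarevich that over a number field only finitely many curves of a given genus $g\geq2$ have good reduction outside a given finite set of places.
The analogue holds for $K3$ surfaces \cite{An2}, \cite{She}, where the Kuga--Satake construction leads back to abelian varieties.
No such construction is available for regular elliptic surfaces of Kodaira dimension one.
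Nor can one apply the theorem of Faltings to the trigonal branch curve, since this curve may acquire simple singularities at any number of primes where the surface has good reduction.

Lawrence and Venkatesh \cite{LV} found that big monodromy can take the place of abelian varieties, and proved non-density over $\Z[1/S]$ for hypersurfaces of large dimension and degree.
Their method gives finiteness for very irregular varieties \cite{LS}, \cite{KrM}, by means of rank one local systems, which a simply connected surface lacks.
For general period maps the integral points are known to be sparse \cite{ELV}.

For regular elliptic surfaces the monodromy is supplied by L\"onne \cite{Lo}, who determined it exactly.
The obstacle is the weight.
The criterion \cite[Thm.~10.1]{LV} needs the variety of Hodge flags to have larger dimension than the centraliser of the Hodge cocharacter, and in weight two this never happens.
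For elliptic surfaces the two dimensions are about $10.5\,p_g^2$ and $51\,p_g^2$.

From \cite{LV} we keep the $p$-adic period map, the use of self-dual filtrations, and the choice of the auxiliary prime by means of the Hodge--Tate cocharacter.
The new steps are in the first two of our four sections.
In the first we count Hodge flags in a way which is not spoilt by a very large eigenspace of Frobenius. This suffices unless the Galois representation is almost isotypic.
In the second we show that in the remaining case the dominant constituents are characters or come from a modular form, so that known vanishing theorems for Selmer groups provide enough semisimplicity.
The third section deduces non-density for general families of surfaces, Theorem~\ref{general}.
The last one returns to elliptic surfaces, where we pass from non-density to finiteness in the spirit of \cite{BKU}.

An elliptic surface will always be relatively minimal over $\PP^1$ with a section. We put $n=\chi({\cal O}_X)=p_g+1$.
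A surface $X$ over $\Q$ has {\it good reduction outside $S$} if it extends, with fibration and section, to a smooth projective family of elliptic surfaces over $\Z[1/S]$.
We write $T_X$ for the transcendental part of $H^2(X(\C),\Q)$.

\begin{main}
Let $n\geq5\cdot10^7$ and let $S$ be any finite set of primes. Then the elliptic surfaces over $\Q$ with $\chi=n$ and good reduction outside $S$ are not Zariski dense in their moduli space.
Those among them with geometric Picard number at most $5n$ and Hodge group $SO(T_X)$, in particular the Hodge generic ones, fall into finitely many isomorphism classes over $\Qb$.
\end{main}

The bound on $n$ is independent of $S$ and has not been optimised.
We do not obtain finiteness for the remaining surfaces, and the proof uses that the ground field is $\Q$.

\section*{Hodge flags with prescribed graded pieces}

In the first three sections we fix positive integers $h,q,b$ with
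\begin{equation}\label{num}
q\geq4h+b,\qquad h\geq1000\,b^2.
\end{equation}
Let $V$ be a non-degenerate quadratic space of dimension $2h+q$ over $E=\Qb_p$, and $\Fl$ the variety of its isotropic $h$-planes.

Given $\varphi\in O(V)$, call a subspace {\it spectral} if it is a sum of generalised eigenspaces.
We call $\varphi$ {\it admissible} if there is a decomposition into spectral subspaces
$$
V=(V^+\oplus V^-)\perp V^0,\qquad V^\pm\text{ isotropic},\qquad h-b\leq\dim V^+\leq h.
$$
We call $\varphi$ {\it split} if for some such decomposition one of the following holds:
\begin{enumerate}
\item[(a)] $V^+$ is the direct sum of two spectral subspaces of dimension $\geq b$,
\item[(b)] $V^0$ is the orthogonal sum of two spectral subspaces of dimension $\geq b$,
\item[(c)] $V^0$ contains an isotropic spectral subspace of dimension $\geq2h$.
\end{enumerate}
Both properties depend only on the characteristic polynomial.
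They are constructible, and under any identification $E\cong\C$ they persist under small perturbations. Hence they define Zariski open subsets of $O(V)$.

Positive integers with sum $t\geq3b$ can be divided into two groups of sum $\geq b$ each, unless one of them exceeds $t-b$.
Apply this to the multiplicities of the eigenvalues on $V^+$, and to those of the sets $\{\lambda,\lambda^{-1}\}$ on $V^0$. In view of (c) we get:
\begin{enumerate}
\item[$(*)$] If $\varphi$ is admissible but not split, then each of $V^+$ and $V^0$ contains a generalised eigenspace of codimension $<b$. For $V^0$ its eigenvalue is $\pm1$.
\end{enumerate}

A {\it type} $\tau$ consists of a graded quadratic space $\bigoplus V_i$, in which $V_i$ is dual to $V_{-i}$ and orthogonal to the other summands, a graded isometry, and a graded isotropic subspace $\bigoplus F_i$ such that
$$
\dim F_i=\dim F_{-i}\quad\text{for all }i.
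$$
Let $s(\tau)$ be the dimension of the image of the automorphism group of $\tau$ in $GL(\bigoplus F_i)$.
A decreasing filtration of $V$ is {\it self-dual} if $V_{\geq i}^\perp=V_{\geq1-i}$.
We say that $F\in\Fl$ is {\it of type} $\tau$ if the graded object associated to $(V,\varphi,F)$ by some $\varphi$-stable self-dual filtration is isomorphic to $\tau$.

\begin{lemma}\label{gram}
Let $W$ be a non-degenerate quadratic space of dimension $t$. The maps $E^r\to W$ with a given Gram matrix have codimension $\geq r(r+1)/2$ in $\Hom(E^r,W)$ if $t\geq2r$, and codimension $\geq tr/4$ if $t\leq2r$.

Let $U$ be a vector space of dimension $u\geq2r$. The pairs of maps $y:E^r\to U$, $z:E^r\to U^*$ with a given matrix $(ye_i,ze_j)$ have codimension $\geq r^2$.
\end{lemma}

\proof
By homogeneity no fibre has larger dimension than the fibre over zero.
The maps with isotropic image of dimension $j\leq\min(r,t/2)$ depend on $j(t+r)-j(3j+1)/2$ parameters.
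If $t\geq2r$ this is largest for $j=r$. If $t\leq2r$ it is at most $tr/2+t^2/8\leq3tr/4$.
The pairs with vanishing matrix and $y$ of rank $j\leq r$ depend on $j(u-j)+ru\leq2ru-r^2$ parameters.
\qed

\begin{prop}\label{count}
Let $\varphi$ be admissible and $\tau$ a type. If $\varphi$ is split, or if $s(\tau)\geq h^2/(200b)$, then the planes of type $\tau$ lie in a closed subset of $\Fl$ of codimension at least $bh/20$.
\end{prop}

\proof
Let $Z\subset O(V)$ be the centraliser of the semisimple part $\varphi_s$. It is a product $Z'\times Z''$, where $Z'\subset GL(V^+)$ acts dually on $V^-$ and $Z''\subset O(V^0)$.

A $\varphi$-stable self-dual filtration can be split compatibly with the form and with $\varphi_s$.
If planes of type $\tau$ exist, we may therefore identify the graded space of $\tau$ with $V$, respecting the form and $\varphi_s$.
A homogeneous basis of $\bigoplus F_i$ gives a grading of $E^h$ and a map $x_0:E^h\to V$ of degree zero.
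Up to the action of $Z$, each plane of type $\tau$ is the image of a map $x:E^h\to V$ such that $x-x_0$ raises degrees.

Write $x=(x',x'')$ with
$$
x'\in R:=\Hom(E^h,V^+\oplus V^-),\qquad x''\in\Hom(E^h,V^0).
$$
The group $G=GL_h\times Z'$ acts on $R$. Both $R$ and the Lie algebra $\g$ of $G$ are graded, with equal dimensions in opposite degrees. Put
$$
e=\dim R-\dim\g,\qquad e_0=\dim R_0-\dim\g_0.
$$
With $v=\dim V^+$ we have $e\geq2hv-h^2-v^2\geq-b^2$.
Let $\Sigma$ be the stabiliser of $x_0'$ in the degree zero subgroup of $G$, and $\sigma$ its dimension.
Then $\sigma\geq s(\tau)$. Also $e_0\geq-\sigma$, since the orbit of $x_0'$ under that subgroup lies in $R_0$.

Let ${\cal T}$ be the set of all maps $x$ with isotropic image and $x'\in x_0'+R_{>0}$.
Isotropy prescribes the Gram matrix of $x''$ in terms of $x'$, so by lemma~\ref{gram}
\begin{equation}\label{dimT}
\dim{\cal T}\leq\dim R_{>0}+h\dim V^0-h(h+1)/2.
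\end{equation}
Let ${\cal T}'\subset{\cal T}$ be defined by the further equations
\begin{equation}\label{extra}
(\pi xu,xu')=(\pi x_0u,x_0u')
\end{equation}
for all $u,u'\in E^h_{\geq0}$ and all spectral projections $\pi$ onto subspaces of $V^0$.
These equations hold if $x-x_0$ raises degrees, and they are invariant under $Z''$.
Hence every basis of a plane of type $\tau$ belongs to $G{\cal T}'\subset G{\cal T}$.
Let $\gamma$ be the difference between the right hand side of (\ref{dimT}) and $\dim{\cal T}'$.

Both ${\cal T}$ and ${\cal T}'$ are stable under the unipotent group with Lie algebra $\g_{>0}$, and ${\cal T}$ is also stable under $\Sigma$.
The bases of all isotropic $h$-planes form a variety of dimension $\dim R+h\dim V^0-h(h+1)/2$, and $\dim R_{\leq0}-\dim\g_{\leq0}=(e+e_0)/2$.
So ${\cal T}$ and ${\cal T}'$ give two estimates for the codimension $c$ in question,
$$
c\geq\frac{e+e_0}2+\sigma\geq\frac{e+\sigma}2,\qquad\quad
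c\geq\frac{e+e_0}2+\gamma\geq\frac{e-\sigma}2+\gamma.
$$
If $s(\tau)\geq h^2/(200b)$, the first one and (\ref{num}) prove the claim.
The average of the two is $c\geq(e+\gamma)/2$. For split $\varphi$ it thus suffices to show that $e+\gamma\geq bh/8-b^2$.

In case (a) the group $Z'$ preserves the two summands. Hence $e\geq2b(v-b)-b^2$, which is enough.

In the other cases we show $\gamma\geq bh/8$. Choose $r=\lceil h/2\rceil$ basis vectors in $E^h_{\geq0}$.

In case (b) let $V^0=W_1\perp W_2$ with $b\leq\dim W_1\leq\dim W_2$, so that $\dim W_2\geq2h$.
Equations (\ref{extra}) prescribe the Gram matrix of the $W_1$-component of $x$ on the $r$ chosen vectors. By lemma~\ref{gram} this has codimension at least $bh/8$.
Isotropy then still imposes $h(h+1)/2$ conditions on the $W_2$-component.

In case (c) write $V^0=(U\oplus U^*)\perp W$ with spectral summands and $\dim U\geq2h$. Let $y,z$ be the components of $x$ in $U,U^*$, and fix the other components.
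Isotropy prescribes the symmetric part of the matrix $(ye_i,ze_j)$, and (\ref{extra}) prescribes a principal $r\times r$ block.
By lemma~\ref{gram} we get $\gamma\geq r(r-1)/2\geq bh/8$.
\qed

\section*{Almost isotypic Galois representations}

In this section $\rho:G_\Q\to O(V)$ is a continuous representation with the following properties, which are those of a summand of $H^2(1)$ of a surface with good reduction at $p$.
It is unramified almost everywhere and pure of weight zero.
It is crystalline at $p$, with Hodge--Tate weights $-1,0,1$ of multiplicities $h,q,h$.
Both eigenvalues of complex conjugation have multiplicity at least $h$.

\begin{lemma}\label{sym}
In every subquotient of $\rho$ the Hodge--Tate weights $1$ and $-1$ have the same multiplicity.
There is a $G_\Q$-stable self-dual filtration of $V$ whose graded pieces are semisimple, and irreducible or zero in non-zero degrees.
\end{lemma}

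\proof
The determinant of a subquotient is a Hodge--Tate character of $G_\Q$, hence a power of the cyclotomic character up to a character of finite order. By purity the exponent is zero.

If $V$ has an irreducible isotropic subrepresentation $W$, we pass to $W^\perp/W$ and use induction. Otherwise every irreducible subrepresentation is non-degenerate and splits off, so $V$ is semisimple.
\qed

In particular the semisimplification $\rho^{ss}$ is again orthogonal. Let $H\subset O(V)$ be the Zariski closure of its image, a reductive group.
By \cite{Se} the identity component $H^0$ has a cocharacter $\mu$ which is conjugate to the Hodge--Tate cocharacter.

\begin{lemma}\label{scalar}
Let a reductive group, not necessarily connected, act on a space of dimension $t>8b$, such that each element has a generalised eigenspace of codimension $<b$. Then some character occurs with multiplicity at least $t-4b$.
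\end{lemma}

\proof
We work over $\C$. On a maximal compact subgroup the trace has absolute value at least $t-2b$.
So the multiplicities of the irreducible constituents satisfy $\sum m_i^2\geq(t-2b)^2$ and $\sum m_i\leq t$.
The largest is at least $t-4b>t/2$, and must belong to a character.
\qed

\begin{prop}\label{structure}
Suppose that no element of $H$ is split. Then
$$
\rho^{ss}=A^{\oplus m}\oplus L\oplus J,\qquad m\geq h-6b,\qquad\dim J\leq40b,
$$
where $A$ is irreducible and self-dual with the Hodge--Tate weight $1$ occurring once, and $L$ is a self-dual sum of characters of finite order. One of the following holds:
\begin{enumerate}
\item[(i)] $A$ is induced from a character of an imaginary quadratic field,
\item[(ii)] $\dim A=2$ and $H^0$ acts on $A$ through $SL_2$,
\item[(iii)] $\dim A=3$, $H^0$ acts on $A$ through $SO_3$, and each summand of $L$ is $\det A$.
\end{enumerate}
\end{prop}

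\proof
Let $T$ be a maximal torus containing the image of $\mu$.
A general element of $T$ is admissible with respect to the three weight spaces of $\mu$.
By $(*)$ there is a weight $\xi$ of $T$ with $\langle\xi,\mu\rangle=1$ and multiplicity $>h-b$, and the zero weight space $V^T$ has dimension $>q-b$.
The weights other than $0,\pm\xi$ have total multiplicity $<3b$.

Choose positive roots such that $\mu$ is dominant. For positive roots $\alpha$ the weight spaces of the $\xi+\alpha$ have $\mu$-weight one, so their total dimension is $<b$.
Hence the space $M$ of highest weight vectors of weight $\xi$ has dimension $>h-2b$.
The irreducible $H^0$-module $A_0$ of highest weight $\xi$ thus occurs more than $3b$ times, and can have no weights but $0,\pm\xi$.
It is therefore a character, the standard representation of $SL_2$, or that of $SO_3$.

The normaliser of $T$ in $H$ preserves $\{\pm\xi\}$. Let $N$ be the stabiliser of $\xi$ in it, and $H'=H^0N$.
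Then $H'$ has index at most two in $H$. If $\dim A_0>1$ then $H'=H$, since the Weyl group of $H^0$ already exchanges $\pm\xi$.
The group $N$ acts on $V^T$, and on $M$, which is the $\xi$-weight space of the $A_0$-isotypic component.

Let $\nu$ be the sum of the finitely many $N$-conjugates of $\mu$. It commutes with $N$, and its top weight space lies between the weight space of $\xi$ and the top weight space of $\mu$.
So for $g\in N$ and general $t$ the element $g\nu(t)$ is admissible, with $M\subset V^+$ and $V^T\subset V^0$.
Since $\nu(t)$ is scalar on $M$ and on $V^T$, we may apply $(*)$ and lemma~\ref{scalar} to both spaces.
We get a character $\xi'$ of $N$ which occurs in $M$ with multiplicity $m\geq h-6b$, and a character $\chi$ of $N$ whose eigenspace in $V^T$ has codimension $\leq4b$.
As $V^T$ is self-dual, $\chi^2=1$.

An eigenvector for $\xi'$ in $M$ generates a copy of $A_0$ which is stable under $H'$, and the resulting $H'$-module does not depend on the vector.
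If $H'=H$ we call it $A$. By lemma~\ref{sym} it is not a character, so it has dimension two or three.
If $H'\neq H$ it is a character, and we let $A$ be its induction to $H$. The Hodge--Tate weights of $A$ are distinct, so the quadratic field is imaginary.
In either case the eigenspace of $\xi'$ generates $A^{\oplus m}$. The dual of $A$ occurs as often as $A$, and $2m>h$, so $A$ is self-dual.

In a complement of $A^{\oplus m}$ the non-zero weights of $T$ have total multiplicity $\leq15b$.
In a non-trivial irreducible $H^0$-module the root vectors embed the zero weight space into the sum of the other weight spaces.
So the constituents of the complement on which $H^0$ acts non-trivially have total dimension $\leq30b$.

The remaining constituents lie in $V^T$, and each is a sum of at most two irreducible $N$-modules of equal dimension.
Those on which $N$ does not act by $\chi$ thus have total dimension $\leq8b$.
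On the others $H'$ acts by scalars, so they are characters of $H/H^0$. Let $L$ be their sum.

Finally, if $\dim A=3$ then $N$ acts on $A^T$ by $\det A$, and also by $\chi$ because $m>4b$. Since $H=H^0N$, each summand of $L$ equals $\det A$.
\qed

We call $A$ and the characters in $L$ the {\it principal} constituents.
In cases (ii) and (iii) the representation $A$ defines a homomorphism $G_\Q\to PGL_2(\Qb_p)$.
We say that $p$ is {\it large} for $\rho$ if $p>7$ and if, in these two cases, the image contains a conjugate of $PSL_2(\Z_p)$.

The next lemma rests on the following theorems. In them all representations are continuous and almost everywhere unramified, and $\omega$ is the mod $p$ cyclotomic character.
\begin{enumerate}
\item (Kato \cite[Thm.~14.2]{Ka}) If $V_f$ is the cohomological $p$-adic representation of a newform of weight $k$, and $1\leq j\leq k-1$, $j\neq k/2$, then $H^1_f(\Q,V_f(j))=0$.
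\item (Calegari \cite[Thm.~1.1]{Ca}) Let $p>7$, and let $r:G_\Q\to GL_2(\Qb_p)$ be de Rham with distinct Hodge--Tate weights. If $\bar r$ is absolutely irreducible, not dihedral, and locally at $p$ not a twist of an extension of $1$ by $\omega$, then $r$ is modular, in particular odd.
\item (Pan \cite[Thm.~1.0.4]{Pan}, completing work of Skinner--Wiles, Kisin and others) For $p\geq5$ every odd irreducible $r:G_\Q\to GL_2(\Qb_p)$ which is de Rham with distinct Hodge--Tate weights is modular up to twist.
\item (A'Campo \cite[main theorem]{AC}) Let $p>3$, let $K$ be imaginary quadratic, and let $r:G_\Q\to GL_3(\Qb_p)$ be such that $r|_{G_K}$ is attached to a cohomological cuspidal automorphic representation unramified above $p$. Suppose that $\bar r|_{G_K}$ is absolutely irreducible and decomposed generic, that $\bar r(G_{K(\zeta_p)})$ is enormous, and that the Weil--Deligne representations of $r|_{G_K}$ away from $p$ are generic. Then every class in $H^1(\Q,\End r)$ which is almost everywhere unramified and de Rham at $p$ is zero.
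\end{enumerate}

\begin{lemma}\label{ext}
In the situation of prop.~\ref{structure} let $p$ be large for $\rho$. Then every subquotient of $\rho$ with only principal constituents is semisimple.
\end{lemma}

\proof
It suffices to show that an extension of one principal constituent by another splits if it is crystalline at $p$ and almost everywhere unramified.

In case (i) we have $A=\Ind\psi$, where the conjugate of $\psi$ is $\psi^{-1}$.
The $\Hom$ of two principal constituents is a sum of characters of finite order and of representations $\Ind\lambda$, with $\lambda$ an algebraic Hecke character of infinity type $(j,-j)$, $j=1,2$.
All these are potentially unramified and pure of weight zero at the primes $\ell\neq p$, so there $H^1=H^1_f$, and our classes lie in the global $H^1_f$.
For a character of finite order this group vanishes by the finiteness of class numbers.
The representation $\Ind\lambda$ is $V_f(j)$ for a newform $f$ of weight $2j+1$ with complex multiplication, so the theorem of Kato applies.

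Case (ii) does not occur.
Indeed $\bar A$ is absolutely irreducible and not dihedral, since $p$ is large.
By Fontaine--Laffaille theory it is either irreducible locally at $p$, or inertia acts on its constituents by $\omega$ and $\omega^{-1}$, whose ratio is not $\omega^{\pm1}$.
So $A$ is odd by the theorem of Calegari. But $A$ is self-dual, hence symplectic, and has trivial determinant.

In case (iii) the representation $A_1=A\otimes\det A$ takes values in $SO_3=PGL_2$.
Complex conjugation acts non-trivially on it, for otherwise it would be scalar on $A^{\oplus m}\oplus L$, which has codimension $<h$.
By a theorem of Tate, $A_1$ lifts to an almost everywhere unramified $r:G_\Q\to GL_2(\Qb_p)$, and locally at $p$ it has a crystalline lift, see \cite[\S3.2]{Pat}.
The two differ at $p$ by a character, whose restriction to inertia extends to $G_\Q$.
After a twist $r$ is thus crystalline with weights $0,1$. It is odd and irreducible, so it comes from a newform of weight two, of level prime to $p$ and without complex multiplication.

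We check the hypotheses of the theorem of A'Campo for $A_1$ and any imaginary quadratic field $K$.
The automorphic representation is the base change of the Gelbart--Jacquet lift of the newform.
The Weil--Deligne representations of a newform are pure by the theorems of Deligne and Carayol, so those of $A_1|_{G_K}$ are generic.
The group $\bar A_1(G_{K(\zeta_p)})$ contains the perfect group $PSL_2(\F_p)$. So it is absolutely irreducible, and for $p>7$ it is enormous by \cite[\S7.1]{ACC}.
By Dickson's classification the abelianisation of $\bar A_1(G_\Q)$ has order at most two. Hence the compositum of $K$ with the field cut out by $\bar A_1$ does not contain $\zeta_p$.
A prime $\ell\not\equiv1\bmod p$ which splits completely in this compositum shows that $\bar A_1|_{G_K}$ is decomposed generic.

So there are no non-zero crystalline classes in $H^1(\Q,\End A)$. The other coefficient modules which occur are $A\otimes\det A\cong\Lambda^2A$ and the trivial one, and both are summands of $\End A$.
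\qed

A $G_\Q$-stable self-dual filtration of $V$ defines a type: apply $D_{cris}$ to the associated graded, and take the crystalline Frobenius and the first step $F^1$ of the Hodge filtration.
The condition on the dimensions holds by lemma~\ref{sym}.

\begin{prop}\label{coarse}
Suppose that no element of $H$ is split and that $p$ is large for $\rho$. Then there is a $G_\Q$-stable self-dual filtration with semisimple graded pieces whose type $\tau$ satisfies $s(\tau)\geq h^2/(200b)$.
\end{prop}

\proof
Start with the filtration of lemma~\ref{sym}, and mark the graded pieces which have a constituent that is not principal.
There are at most $40b$ of them, and they are placed symmetrically.
Merge each maximal sequence of consecutive unmarked pieces into a single piece, which is semisimple by lemma~\ref{ext}.
After renumbering we get a self-dual filtration with at most $81b$ non-zero pieces.

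Let $m_i$ be the multiplicity of $A$ in degree $i$.
The automorphism group of the graded orthogonal representation contains the product of the groups $GL_{m_i}$, $i>0$, and of an orthogonal or symplectic group in $m_0$ variables.
This product acts faithfully on $F^1$, since $F^1D_{cris}(A)$ is a line. Therefore
$$
s(\tau)\geq\frac12\Big(\sum_im_i^2-h\Big)\geq\frac12\Big(\frac{(h-6b)^2}{81b}-h\Big)\geq\frac{h^2}{200b}.
$$
\qed

\section*{Families with big monodromy}

Let ${\cal X}\to{\cal B}$ be a smooth proper family of surfaces over a base of finite type over $\Z[1/S]$.
For the sake of simultaneous resolutions we allow ${\cal X}$ and ${\cal B}$ to be locally quasi-separated algebraic spaces.
A point $y\in{\cal B}(\Q)$ is called {\it integral} if for each $p\notin S$ it extends to a $\Z_p$-point over which ${\cal X}$ is projective.

Let $Y\subset{\cal B}_\Q$ be a smooth, geometrically irreducible, locally closed subvariety over which the family is projective.
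In the second cohomology of the fibres, twisted by $(1)$, let ${\cal V}$ be the orthogonal complement of the N\'eron--Severi group of the geometric generic fibre of $Y$. We use its Betti, de Rham and $\ell$-adic realisations.
We say that $Y$ has {\it big monodromy} if the Zariski closure of the monodromy group of ${\cal V}$ on $Y(\C)$ contains the special orthogonal group.

\begin{thm}\label{general}
Let $Y$ have big monodromy, let $h,q,h$ be the Hodge numbers of ${\cal V}$, and let $d$ be the generic rank of its period map.
Suppose that for some integer $b\geq1$
$$
q\geq4h+b,\qquad h\geq1000\,b^2,\qquad d<bh/20.
$$
Then the integral points are not Zariski dense in $Y$.
\end{thm}

We first recall the analytic part of the method, following \cite[\S\S3, 9]{LV}.
Fix $p\notin S$. Each of the finitely many points of ${\cal B}(\F_p)$ lifts to an $\F_p$-point of an affine \'etale chart ${\cal B}'$, and by Hensel's lemma the $\Z_p$-points through it lift as well.
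Let $Y'$ be a resolution of the closure of the preimage of $Y$ in ${\cal B}'_\Q$, which is an isomorphism over that preimage.
The summand ${\cal V}$ extends to $Y'$. Each geometric component of $Y'$ is generically finite and dominant over $Y$, so it has big monodromy and period rank $d$.
The points of $Y'(\Q_p)$ over ${\cal B}'(\Z_p)$ form a compact set.

Near a point $y_0$ of this set the Gauss--Manin connection identifies the de Rham cohomology of the fibres with that at $y_0$. On a small neighbourhood $\Omega$ this is the identification through the crystalline cohomology of the common special fibre \cite{BO}.
Let $V$ be the de Rham fibre of ${\cal V}$ at $y_0$ with scalars extended to $\Qb_p$. Transport of $F^1$ defines the analytic period map $\Phi:\Omega\to\Fl$.
By the crystalline comparison theorem there is a $\varphi\in O(V)$ such that
\begin{equation}\label{cris}
D_{cris}({\cal V}_y\otimes\Qb_p)\cong(V,\varphi,\Phi(y))
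\end{equation}
as quadratic spaces with Frobenius and $F^1$, for all lifts $y\in\Omega$ of integral points of $Y$.

\begin{lemma}\label{trans}
Let $Z\subset\Fl$ be closed of codimension $>d$. Then near $y_0$ the set $\Phi^{-1}(Z)$ lies in a proper closed subvariety of the component of $Y'$ through $y_0$.
\end{lemma}

\proof
This is \cite[Lemma 9.3]{LV} with $d$ in place of $\dim Y$, and the proof is the same.
Choose an isomorphism $\Qb_p\cong\C$. The Taylor series of $\Phi$ at $y_0$ is determined by an algebraic differential equation, so it becomes that of the complex period map $\Phi_\C$.
The fibres of $\Phi_\C$ have codimension at most $d$, hence so have the finitely many components of the germ $\Phi_\C^{-1}(Z)$.
Since the monodromy is big, the Ax--Schanuel theorem \cite[Thm.~1.1]{BT} says that a component of $\Phi_\C^{-1}(Z)$ of smaller codimension than $Z$ lies in a proper algebraic subvariety.
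So a non-zero regular function vanishes on the germ.
A power of it lies in the ideal generated by the pulled back equations of $Z$ in the ring of formal power series. By faithful flatness the same holds in the ring of $p$-adically convergent series.
\qed

\noindent{\it Proof of theorem~\ref{general}: }
We may assume that $S$ contains $2,3,5,7$.
For an integral point $y$ and a prime $p\notin S$, the characteristic polynomial $P_p$ of Frobenius on the $\ell$-adic realisation of ${\cal V}_y$ is rational, pure of weight zero and independent of $\ell\neq p$ by the Weil conjectures. It is also that of the crystalline Frobenius \cite{KM}.
By the finiteness lemma of Faltings \cite[Lemma 2.3]{LV}, applied to ${\cal V}_y(-1)$ with $\ell=2$, only finitely many collections $(P_p)$ occur.
So it suffices to treat the integral points with one given collection.
They have the same semisimplification $\rho_\ell$ for each $\ell$. Let $H_\ell$ be the Zariski closure of its image.

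We now choose the auxiliary prime. If some $P_p$, $p\notin S$, is the characteristic polynomial of a split element, we take this $p$.

Otherwise no $H_\ell$ contains a split element, because the condition is open and Frobenius elements are dense.
For $\ell\notin S$ the admissible elements form an open subset of $H_\ell$ which contains $\mu(t)$ for $t\neq\pm1$. By the theorem of Chebotarev, $P_p$ is admissible for a set of primes of positive density.
On the other hand, by \cite[Thm.~3.17]{La}, for a set of primes $p$ of density one the image of $\rho_p$ in the adjoint group of $H_p^0$ contains the image of a hyperspecial maximal compact subgroup of the simply connected cover.
On a factor of type $A_1$ such a subgroup is a conjugate of $SL_2$ of the integers of an unramified extension of $\Q_p$. Hence these primes $p\notin S$ are large for $\rho_p$.
We take $p$ in the intersection of the two sets.

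For each of our points $y$ choose a self-dual filtration of ${\cal V}_y\otimes\Qb_p$ with semisimple graded pieces, by lemma~\ref{sym} in the first case and by prop.~\ref{coarse} in the second.
The sum of the graded pieces is $\rho_p$, their degrees may be bounded by $2h+q$, and a non-degenerate invariant quadratic form on a semisimple representation over $\Qb_p$ is unique up to an automorphism.
So only finitely many types arise.

Consider a neighbourhood $\Omega$ which contains a lift of one of our points. By (\ref{cris}) and the strict exactness of $D_{cris}$, the plane $\Phi(y)$ is of one of these types for every such lift $y\in\Omega$.
In the first case $\varphi$ is split. In the second it is admissible and the types satisfy $s(\tau)\geq h^2/(200b)$.
By prop.~\ref{count} all these planes lie in a closed subset of codimension $\geq bh/20>d$.
By lemma~\ref{trans} the lifts in a smaller neighbourhood of $y_0$ are not Zariski dense, and by compactness finitely many such neighbourhoods suffice.
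\qed

\section*{Elliptic surfaces}

Let $n\geq5\cdot10^7$, and assume without loss of generality that $2,3\in S$. Consider the Weierstrass surfaces
$$
z^2=y^3+g_2(x_0,x_1)\,y+g_3(x_0,x_1),\qquad\deg g_2=4n,\quad\deg g_3=6n.
$$
Those with at most rational double points are parametrised by an open subscheme ${\cal W}$ of the affine space of dimension $10n+2$ over $\Z[1/S]$.
By \cite[Thm.~1]{Ar} their simultaneous minimal resolutions are represented by a locally quasi-separated algebraic space ${\cal B}\to{\cal W}$, which carries a smooth proper family.
The map is locally of finite type and bijective on points with values in a field, hence of finite type. It is an isomorphism over the locus of smooth Weierstrass surfaces.

An elliptic surface with $\chi=n$ and good reduction outside $S$ is the resolution of its Weierstrass model over the principal ideal domain $\Z[1/S]$. So it comes from an integral point of ${\cal B}$.

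For every $Y\subset{\cal B}_\Q$ we have $h=n-1$ and $d\leq10n+2$. Moreover $q\geq5n$ if some fibre has Picard number at most $5n$, since $h^{1,1}=10n$.
In this case the numerical hypotheses of theorem~\ref{general} hold with $b=201$.
The two corollaries below thus complete the proof of the main theorem.

\begin{cor}
The elliptic surfaces with $\chi=n$ and good reduction outside $S$ are not Zariski dense in moduli.
\end{cor}

\proof
Let $Y$ be the locus of smooth Weierstrass surfaces.
It contains the family without multiple fibres which L\"onne obtains from a Morsification of $z^2+y^3+x^{6n-1}$.
By \cite[Prop.~1]{Lo} its vanishing cycles make the orthogonal complement of fibre and section a complete vanishing lattice. So its monodromy group has finite index in the orthogonal group of this indefinite lattice \cite{Eb}.
By the density theorem of Borel, $Y$ has big monodromy, with generic Picard number two.

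By theorem~\ref{general} the images of the integral points have a proper closure in ${\cal W}_\Q$.
This closure is stable under the coordinate changes $GL_2\times{\mathbf G}_m$, because the points of this group over $\Z[1/S]$ are Zariski dense. Hence it is not dense in moduli.
\qed

To get finiteness we have to control the monodromy of subvarieties.

\begin{lemma}\label{hodge}
Suppose that $Y\subset{\cal B}_\Q$ has a fibre $X$ with Hodge group $SO(T_X)$. Then $Y$ has big monodromy or constant period map.
\end{lemma}

\proof
Write the rational Betti fibre of ${\cal V}$ at $X$ as $V=T_X\perp P$. The space $P$ is definite and of type $(0,0)$.
The Lie algebra $\g$ of the generic Hodge group of $Y$ contains $\so(T_X)$. Decomposing $\so(V)$ under $\so(T_X)$ we find
$$
\g=\so(T_X)\oplus(T_X\otimes P')\oplus{\mathfrak k},\qquad P'\subset P,\quad{\mathfrak k}\subset\so(P),
$$
and ${\mathfrak k}$ preserves $P'$.
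So $T_X\oplus P'$ is stable under $\g$, and so is its orthogonal complement. That complement then has type $(0,0)$ at a very general point too, and it vanishes by the definition of ${\cal V}$.
Hence $\g$ contains $T_X\otimes P$ and equals $\so(V)$.

The connected algebraic monodromy group is normal in the generic Hodge group \cite{An1}, so it is $SO(V)$ or trivial. In the second case the period map is constant by the theorem of the fixed part.
\qed

\begin{cor}
The elliptic surfaces with $\chi=n$, good reduction outside $S$, geometric Picard number at most $5n$ and Hodge group $SO(T_X)$ fall into finitely many isomorphism classes over $\Qb$.
\end{cor}

\proof
Consider an irreducible component of the Zariski closure in ${\cal B}_\Q$ of any set of integral points with these properties. It is geometrically irreducible, since its rational points are dense.
Let $Y$ be a smooth dense open subvariety of it over which the family is projective.
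By theorem~\ref{general} it does not have big monodromy, so by lemma~\ref{hodge} its period map is constant.
In particular no fibre has maximal Picard number.

An elliptic surface over $\PP^1$ with a section and $p_g>1$ satisfies the infinitesimal Torelli theorem, unless it has constant $j$-invariant, maximal Picard number and finitely many sections \cite[Thm.~1.1]{Kl}.
So the local classifying maps from $Y$ to the Kuranishi spaces are constant, and all fibres over $Y$ are geometrically isomorphic.
The points outside $Y$ have a strictly smaller closure, and the claim follows by noetherian induction.
\qed

\end{document}
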